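\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\diff}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{\underline{#1}}\par\nobreak}
\allowdisplaybreaks

\title[Weak-BV stability without genuine nonlinearity]{Weak-BV Stability for $2\times2$ Hyperbolic Systems without Genuine Nonlinearity}
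\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove weak-BV uniqueness and H\"older stability for strictly hyperbolic $2\times2$ systems with a convex entropy, with no hypothesis on the nonlinearity of either field. The competing solution is small in $L^\infty$, may have infinite variation, and satisfies one entropy inequality, a trace property and the Liu condition. The trace property is automatic if all convex entropy inequalities hold. In that case the smallness of the competitor can also be dropped, unless a field is linearly degenerate along an arc. For nonlinear elastodynamics with a hardening stress, it follows that every small BV solution is unique among all bounded entropy solutions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction \& main results}
This paper concerns the Cauchy problem
\begin{equation}\label{hs}
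u_t+(f(u))_x=0,\qquad u(0,\cdot)=u_0,
\end{equation}
where $f$ is smooth on an open convex set $\mathcal U\subset\R^2$. The matrix $f'$ has real eigenvalues $\lambda_1<\lambda_2$, with right eigenvectors $r_1,r_2$. There is a smooth entropy pair $(\eta,q)$, with $q'=\eta'f'$ and $\eta''>0$. We do not assume genuine nonlinearity: the functions $\lambda_i'\cdot r_i$ may vanish on any set.

Fix $u_*\in\mathcal U$, let $B_\rho$ be the closed ball of radius $\rho$ about $u_*$, and put $\|\bar u\|_*=\|\bar u-u_*\|_{L^\infty}+TV(\bar u)$. For small $\|\bar u\|_*$, Bianchini \& Bressan \cite{BB} constructed a Lipschitz semigroup of solutions $S_t\bar u$ by vanishing viscosity (see also Ancona \& Marson \cite{AM}). Bressan \& De Lellis \cite{BDL} proved that these are the only small BV solutions whose shocks satisfy the \emph{Liu condition}. This condition says that a shock $(u_-,u_+)$ is no faster than any shock $(u_-,v)$ with $v$ between $u_-$ and $u_+$ on the Hugoniot curve.

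We ask whether $S_t\bar u$ remains unique and stable among solutions that are merely bounded, such as those given by compensated compactness \cite{DiP83}. This property is called weak-BV stability.

All weak solutions below are bounded, and are taken weak$^*$ continuous in time. The entropy inequality includes the initial datum:
\begin{equation}\label{entropic}
\int_0^\infty\!\!\int\big(\eta(u)\phi_t+q(u)\phi_x\big)\diff x\diff t+\int\eta(u_0)\phi(0,\cdot)\diff x\ge0
\end{equation}
for all test functions $\phi\ge0$. We write
\[
\eta(u|v)=\eta(u)-\eta(v)-\eta'(v)(u-v),\quad q(u;v)=q(u)-q(v)-\eta'(v)(f(u)-f(v)).
\]
On compact sets $\eta(u|v)$ is comparable to $|u-v|^2$.

\subsection{Traces and classes of solutions}
Let $\V\subset\mathcal U$ be compact. A \emph{$\sigma$-arc} is either a point of $\V$, or a compact arc in $\V$ of an integral curve of $r_i$ on which $\lambda_i=\sigma$. The functions $f(u)-\sigma u$ and $q-\sigma\eta$ are constant on a $\sigma$-arc, for every entropy pair.

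\begin{definition}\label{trace}
A function $u$ with values in $\V$ has the \emph{trace property} if, for every Lipschitz curve $\gamma$, there are $\dot\gamma(t)$-arcs $K_\pm(t)$, measurable in $t$, such that for all $T>0$
\[
\lim_{r\to0}\frac1r\int_0^T\!\!\int_0^r\dist\big(u(t,\gamma(t)\pm y),K_\pm(t)\big)\diff y\diff t=0 .
\]
The \emph{jumps} of $u$ are the pairs of distinct states $(u_-,u_+)\in K_-(t)\times K_+(t)$, for a.e.\ $t$.
\end{definition}

This is implied by the strong trace property of \cite{LV,CKV,Ch2}. If $u$ is a weak solution, its jumps satisfy the Rankine--Hugoniot relation with speed $\dot\gamma(t)$, and they inherit the entropy inequalities of $u$.

Let $\mathcal S_{weak}(\rho)$ be the class of weak solutions with values in $B_\rho$ that satisfy \eqref{entropic} for the single entropy $\eta$, have the trace property, and have only Liu-admissible jumps. An \emph{entropy solution in $\V$} is a weak solution with values in $\V$ that satisfies \eqref{entropic} for every $C^2$ entropy on $\V$ with nonnegative Hessian. No traces are assumed in this second definition.

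\subsection{Main results}
Our stability results all take the form
\begin{equation}\label{est}
\|u(T)-S_T\bar u_0\|_{L^1(-R,R)}\le C\sqrt{R+T}\,\|u_0-\bar u_0\|_{L^2(-R-\Lambda T,R+\Lambda T)}
\end{equation}
for all $R,T>0$. We begin with nonlinear elastodynamics:
\begin{equation}\label{elast}
w_t-v_x=0,\qquad v_t+p(w)_x=0,\qquad p'<0,\qquad wp''(w)<0\ \text{ for }w\ne0 .
\end{equation}
The model case is $p(w)=-w^3-mw$ with $m>0$. Genuine nonlinearity fails at the undeformed state $w=0$. For this system a \emph{bounded entropy solution} is one that satisfies \eqref{entropic} for all convex $C^2$ entropies on $\R^2$. Such solutions exist for all bounded data \cite{DiP83}.

\begin{theorem}\label{thmE}
Consider \eqref{elast} with $p$ smooth. For every $u_*\in\R^2$ and $M>0$ there are $\eps,C,\Lambda>0$ such that \eqref{est} holds whenever $\|\bar u_0\|_*\le\eps$ and $u$ is a bounded entropy solution with $\|u_0\|_{L^\infty}\le M$. In particular, if $\|\bar u_0\|_*$ is small, $S_t\bar u_0$ is the only bounded entropy solution with datum $\bar u_0$.
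\end{theorem}

The core of the paper is the following theorem, which holds for every flux.

\begin{theorem}\label{thmA}
For every $u_*\in\mathcal U$ there are $\rho,\eps,C,\Lambda>0$ such that \eqref{est} holds whenever $\|\bar u_0\|_*\le\eps$ and $u\in\mathcal S_{weak}(\rho)$.
\end{theorem}

For entropy solutions we use the following assumption. It holds for suitable small neighborhoods of any state.
\begin{enumerate}
\item[(R)] There are smooth Riemann coordinates that map $\V$ onto a closed rectangle, and $\max_\V\lambda_1<\min_\V\lambda_2$.
\end{enumerate}

\begin{theorem}\label{thmT}
Under (R), every entropy solution in $\V$ has the trace property.
\end{theorem}

So for entropy solutions of small oscillation, the only hypothesis left in Theorem \ref{thmA} is the Liu condition. The smallness of $u$ can be removed as well.

\begin{theorem}\label{thmL}
Assume (R), and that every $\sigma$-arc is a point. Let $u_*$ be interior to $\V$ and let $\rho_0>0$ be small. There are $\eps,C,\Lambda>0$ such that \eqref{est} holds whenever $\|\bar u_0\|_*\le\eps$ and $u$ is an entropy solution in $\V$ whose jumps with both states in $B_{\rho_0}$ satisfy the Liu condition.
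\end{theorem}

\begin{remark}
With $\delta=\|u_0-\bar u_0\|_{L^2(\R)}$, the proofs also give
\[
\|u(T)-S_T\bar u_0\|_{L^2(\R)}\le C(\delta+T^{1/4}\delta^{1/2}).
\]
The exponent $\frac12$ is optimal in general, since a perturbation of size $\delta$ can displace a shock by a distance of order $\delta$.
\end{remark}

\begin{remark}
We do not treat large competitors that satisfy only one entropy inequality, nor systems of more than two equations.
\end{remark}

The relative entropy method of Dafermos \cite{Daf79} and DiPerna \cite{DiP79} was extended to shocks, by means of shifts and weights, in \cite{LV,KV,GKV}. Chen, Krupa \& Vasseur \cite{CKV} combined it with front tracking to prove weak-BV uniqueness for a class of genuinely nonlinear $2\times2$ systems. Chen, Faile \& Krupa \cite{CFK} obtained the H\"older estimate, and Cheng, Faile \& Krupa \cite{ChFK} extended it to all genuinely nonlinear $2\times2$ systems, for competitors that are small in $L^\infty$. We take from these works the weight, the non-strict use of the Rankine--Hugoniot speeds, and the idea of bounding the resulting $L^1$ error by the dissipation.

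Without genuine nonlinearity, Cheng treated scalar laws with one inflection point \cite{Ch1}. For systems, he proved $L^2$-stability up to a shift for certain single extremal shocks in concave-convex or convex-concave fields \cite{Ch2}. That paper is our starting point. We know of no earlier weak-BV result for systems with such fields.

Traces for scalar laws with general flux are due to Kwon \& Vasseur \cite{KwV} and Panov \cite{Pa}. For genuinely nonlinear systems, Theorem \ref{thmT} is due to Talamini \cite{Ta}. Like his proof, ours uses level sets of Lipschitz stream functions (see also \cite{ABC}), but it needs no Liouville theorem. See \cite{Kr} for the role of traces when only one entropy is imposed.

The main obstacle is that, without genuine nonlinearity, a small perturbation can split a shock. One shift per shock is then not enough. We cut every wave into small fronts and shift each front separately. This creates a second problem. Each splitting or merging should emit a wave of the other family, and the solution $u$ can force arbitrarily many of them, which would destroy the BV bound. We therefore let the fronts remember their past collisions through a \emph{stress}, which is never lowered when they separate. The monotonicity of the stress gives the BV bound. A potential energy shows that the error made by remembering is paid for by entropy dissipation. The stress is modeled on the convex envelopes of \cite{Bi,BB} and on the pressure of sticky particles \cite{BG}.

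Section \ref{gen} introduces fronts and stresses and states two propositions. Section \ref{thmpf} deduces Theorem \ref{thmA} from them, and Section \ref{proppf} proves them. Section \ref{entsol} treats entropy solutions, and Section \ref{appl} treats elastodynamics.

\section{General framework}\label{gen}
\subsection{Conventions}
Superscripts denote components. Since $\eta''f'$ is symmetric, affine changes of $u$ and $\eta$ reduce us to
\[
u_*=0,\quad f'(0)=\mathrm{diag}(\bar\lambda_1,\bar\lambda_2),\quad \eta(0)=q(0)=0,\quad\eta'(0)=0,\quad\eta''(0)=I.
\]
Near $0$ we normalize $r_i^i=1$. Let $z=(z^1,z^2)$ be Riemann coordinates with $z(0)=0$ and $z'(0)=I$, so that $\nabla z^i$ is a left eigenvector for $\lambda_i$.

Fix disjoint compact intervals $I_1<I_2$, with $\bar\lambda_i$ interior to $I_i$. Take $\Lambda$ so large that $I_i\subset(-\Lambda/2,\Lambda/2)$ and $|q(u;v)|\le\Lambda\eta(u|v)$. We use two facts about the semigroup, for data with $\|\cdot\|_*$ small.
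\begin{enumerate}
\item[(S1)] We have $\|S_t\bar u\|_*\lesssim\|\bar u\|_*$. If $\Lambda$ is large enough, then \cite{BB}
\[
\|S_t\bar u-S_{t'}\bar v\|_{L^1(\alpha,\beta)}\lesssim|t-t'|+\|\bar u-\bar v\|_{L^1(\alpha-\Lambda t,\beta+\Lambda t)}.
\]
\item[(S2)] A small self-similar BV weak solution with Liu-admissible jumps is a trajectory of $S$ \cite{Bi,BDL}.
\end{enumerate}
The constants in $\lesssim$ and $O(\cdot)$ never depend on $\eps$, on the mesh size $\tau$, or on the number of fronts. We argue with the first family; the second is handled by the reflection $x\mapsto-x$.

\subsection{Fronts and stresses}
A \emph{configuration} is a leftmost state together with a finite ordered list of fronts at nondecreasing positions. Each front carries a jump of the coordinates $z$, of one of three types:
\begin{itemize}
\item $(s,\zeta s)$ for a 1-front;
\item $(\zeta s,s)$ for a 2-front;
\item $(s,0)$ or $(0,s)$ for a non-physical front.
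\end{itemize}
We call $|s|>0$ the \emph{strength}, $\sgn s$ the \emph{sign} and $\zeta$ the \emph{slope}. Adding the jumps in order defines a state between any two consecutive fronts, even if they share a position. It also defines a piecewise constant function $\psi$.

A \emph{group} is a maximal set of fronts at one position. It is \emph{pure} if its fronts are all non-physical, or all of one family and one sign. The configuration is \emph{small} if its states lie in $B_\rho$, its slopes and its total strength are at most $\rho$ in absolute value, and each strength is at most $\tau$. All configurations in this section are small.

The 1-fronts, numbered $j=1,\dots,N$ from the left, form a \emph{chain}. The 2-fronts form a second chain, for which the definitions below are made with the indices $1,2$ exchanged. Let $\psi_j^-$ be the left state of front $j$, and let $[\,\cdot\,]_j$ denote the jump across it. Its \emph{mass} and \emph{free speed} are
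\[
m_j=|[u^1]_j|=(1+O(\rho))|s_j|,\qquad b_j=[f^1]_j/[u^1]_j=\bar\lambda_1+O(\rho).
\]
A \emph{stress} is a vector $g=(g_0,\dots,g_N)$ with $g_j\ge0$ and $g_0=g_N=0$. We think of $g_j$ as living in the gap between fronts $j$ and $j+1$. It defines the speeds
\[
\nu_j[g]=b_j-\frac{g_j-g_{j-1}}{m_j}.
\]
We call $g$ \emph{compressive} if $\nu_{j+1}[g]\le\nu_j[g]$ whenever $g_j>0$. For fixed $g_j$, this inequality is preserved when $g_{j\pm1}$ increase. Hence the maximum of two compressive stresses is compressive.

Let $g$ be compressive, and consider a maximal run of fronts joined by gaps with $g>0$. Along the run $\nu_j[g]$ is nonincreasing, starts below $b_j$ and ends above $b_j$. Therefore $\nu_j[g]=\bar\lambda_1+O(\rho)$. Assign to the fronts consecutive cells of lengths $m_j$ on a $\mu$-axis starting at $0$. We view $\nu[g]$ as a step function of $\mu$, and $g$ as a piecewise linear function of $\mu$. Then $g$ is $O(\rho)$-Lipschitz.

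Suppose all groups are pure. For each group in the chain, draw the polygon with horizontal increments $m_j$ and slopes $b_j$. The \emph{Riemann stress} $G$ is the height of this polygon above its convex envelope, and it is zero between groups. Within a group $\nu[G]$ is nondecreasing, and it is constant on each component of $\{G>0\}$. In particular $G$ is compressive.

A stress also prescribes slopes. Let $\chi_l=\nabla z^2\cdot\partial r_1/\partial z^l$ and
\[
Z(v,\gamma,\nu)=\frac{\gamma\chi_1(v)}{\lambda_2(v)-\nu-\gamma\chi_2(v)} .
\]
Applying $\nabla z^2$ shows that any curve with $(f(\varphi)-\gamma r_1(\varphi))'=\nu\varphi'$ satisfies $(z^2)'=Z(\varphi,\gamma,\nu)(z^1)'$. For compressive $g$, let $\bar\nu(\mu)$ be the mean of $\nu[g]$ over $[\mu,\mu+g(\mu)]$, and set
\[
Z_j[g]=\frac1{m_j}\int_{\text{cell }j}Z\big(\psi_j^-,\sgn(s_j)g(\mu),\bar\nu(\mu)\big)\diff\mu .
\]
Then $|Z_j[g]|\lesssim\sum_im_i$. If $g(\mu)>0$, the interval $[\mu,\mu+g(\mu)]$ lies in one component of $\{g>0\}$. So for $g=G$ we have $\bar\nu=\nu[G]$ wherever $G>0$.

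\begin{lemma}\label{stress}
\begin{enumerate}[label=(\alph*)]
\item For compressive stresses $g,\hat g$ on one chain,
\[
\max_j|Z_j[g]-Z_j[\hat g]|\lesssim\|g-\hat g\|_{L^\infty},\qquad\sum_jm_j|Z_j[g]-Z_j[\hat g]|\lesssim\|g-\hat g\|_{L^1}.
\]
\item Modify a chain by inserting, deleting or altering fronts, keeping the order and the signs of the retained ones. Mark the new quantities by hats, give absent fronts mass zero, and let
\[
\delta=\sum_j\big(|\hat m_j-m_j|+|\hat m_j\hat b_j-m_jb_j|\big).
\]
For every compressive $g$ there is a compressive $\hat g$ on the new chain with $\hat g\le g$ in every gap and $\|\hat g-g\|_{L^\infty(\mathrm d\mu)}\lesssim\delta$. Moreover, for each retained front,
\[
|\hat Z_j[\hat g]-Z_j[g]|\lesssim\delta+|\hat\psi_j^--\psi_j^-|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) As $Z$ has a factor $\gamma$ and $\bar\nu$ is bounded, $Z(v,\pm g,\bar\nu)$ is a Lipschitz function of $(v,g,g\bar\nu)$. Also
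\[
g\bar\nu=F(\mu+g(\mu))-F(\mu),\qquad F(\mu)=\int_0^\mu b-g(\mu).
\]
So the two integrands differ by at most $C|g-\hat g|(\mu)+C|g-\hat g|(\mu+g(\mu))$. The map $\mu\mapsto\mu+g(\mu)$ is bi-Lipschitz, and both bounds follow.

(b) Work on the union of the two chains. An inserted front splits a gap, and both parts keep the value of $g$. Put $\nu_j=\nu_j[g]$ for an old front. Give an inserted front the value $\nu_j$ of the nearest old front on its left, or $\bar\lambda_1$ if there is none. Then $g_j=\sum_{i\le j}m_i(b_i-\nu_i)$, and $\nu_{j+1}\le\nu_j$ whenever $g_j>0$.

Let $\tilde g_j=\sum_{i\le j}\hat m_i(\hat b_i-\nu_i)$, so that $|\tilde g_j-g_j|\le C_1\delta$. Define $\hat g_j=(\tilde g_j-C_1\delta)_+$. This is constant across deleted fronts, and $g_j-2C_1\delta\le\hat g_j\le g_j$. Suppose $\hat g>0$ in the gap between consecutive fronts $j<j'$ of the new chain. Then $g>0$ in all the intermediate gaps, so
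\[
\hat\nu_{j'}[\hat g]\le\nu_{j'}\le\nu_j\le\hat\nu_j[\hat g].
\]
Thus $\hat g$ is compressive. The endpoints of the cells move by at most $\delta$, and the values of $g$ and $F$ there change by $O(\delta)$. So these Lipschitz functions, extended by constants, change by $O(\delta)$ uniformly. This gives the remaining bounds.
\end{proof}

\subsection{The weighted relative entropy}
Fix $R,T>0$ and let $\Omega_t=\{|x|<R+\Lambda(T-t)\}$. We study
\[
\E=\int_{\Omega_t}a(x)\,\eta(u(t,x)|\psi(x))\diff x .
\]
The weight $a$ takes values in $[\frac12,1]$. From left to right, it decreases by $A|s|$ across a 1-front, increases by $A|s|$ across a 2-front, and is constant otherwise.

Consider a pure group of 1-fronts, with states $\psi_0,\dots,\psi_n$, weights $a_0,\dots,a_n$ and total mass $m$. If its fronts leave with speeds $c_1\le\dots\le c_n$, put
\[
L=\sum_jm_j|c_j-\nu_j[G]|^2+2\sum_jG_j(c_{j+1}-c_j),\qquad\RR=\sum_jm_j|\zeta_j-Z_j[G]|^2 .
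\]
These measure the errors in the speeds and in the slopes. Suppose the group lies on a curve of speed $\sigma$, on which $u$ has traces $K_\pm$. Its contribution to the rate of change of $\E$ will be bounded by
\begin{align*}
\F(c)={}&a_n\big(q(u_+;\psi_n)-\sigma\eta(u_+|\psi_n)\big)-a_0\big(q(u_-;\psi_0)-\sigma\eta(u_-|\psi_0)\big)\\
&+\sum_j\ \sup_{u\in K_{\sgn(c_j-\sigma)}}(\sigma-c_j)\,[a\eta(u|\psi)]_j .
\end{align*}
Here the choice of $u_\pm\in K_\pm$ does not matter.

\begin{proposition}\label{prop1}
If $A$ is large enough and $\rho$ is small enough in terms of $A$, there are $\kappa,C_0>0$ with the following property. Let $\sigma\in I_1$. Let $K_\pm\subset B_\rho$ be $\sigma$-arcs such that every pair of distinct states in $K_-\times K_+$ is a Liu-admissible shock of speed $\sigma$. Then for every pure group of 1-fronts there are speeds $c_1\le\dots\le c_n$, equal to $\bar\lambda_1+O(\rho)$ and interior to $I_1$, such that
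\[
\F(c)+\kappa L\le C_0(\RR+\tau m).
\]
\end{proposition}

\begin{proposition}\label{prop2}
For a pure group, let $\psi^{fan}$ be obtained by placing front $j$ at $x=\nu_j[G]$. Let $\psi^{R}$ be the value at time $1$ of the semigroup solution with Riemann data $(\psi_0,\psi_n)$. Then
\[
\|\psi^{R}-\psi^{fan}\|_{L^1(-\Lambda,\Lambda)}\lesssim(m\RR)^{1/2}+\tau m .
\]
\end{proposition}

\section{Proof of Theorem \ref{thmA}}\label{thmpf}
Fix $A$ and $\rho$ as in Proposition \ref{prop1}, and let $\tau>0$ be small. By \eqref{entropic}, $\eta(u(t,\cdot))$ has a weak$^*$ right limit at every $t$. This limit equals $\eta(u(t,\cdot))$ for a.e.\ $t$, and is at most $\eta(u_0)$ at $t=0$. We use it to define $\E$ at all times. It suffices to prove \eqref{est} for a.e.\ $T$, since the left side is lower semicontinuous in $T$.

\step{Step 1: The front tracking scheme}
Approximate $\bar u_0$ on $\Omega_0$, within $\tau$ in $L^\infty$, by a step function with no larger variation. Split each jump into 1-fronts and 2-fronts of slope $0$ and strength at most $\tau$. The total strength is $W_0\lesssim\eps$. Both chains start with $g=0$.

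Non-physical fronts move with speed $\Lambda/2$, in the spirit of \cite{Br}. The $i$-fronts move with speeds in $I_i$, chosen in Step 2. The list of fronts changes only at the following \emph{events}. Simultaneous events are processed one at a time.
\begin{enumerate}
\item[(E1)] Two adjacent fronts of different types meet, the faster type being on the left. They exchange places and keep their jumps in $z$.
\item[(E2)] Two adjacent fronts of the same family and opposite signs meet. The smaller strength $s$ is removed from both, and a survivor keeps its slope. The leftover jump, of size $s|\zeta_j-\zeta_{j+1}|$, becomes a non-physical front placed just to the right.
\item[(E3)] A front reaches $\partial\Omega_t$. It is deleted, and $\psi$ is extended outside $\Omega_t$ by constants.
\item[(E4)] The time is a multiple of $\tau$. Each slope $\zeta_j$ is reset to $Z_j[g]$. The difference of the jumps becomes a new front of the other family, with slope $0$, placed just to the right of front $j$. Each non-physical front becomes a 1-front or a 2-front of slope $0$.
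\end{enumerate}
At the end of each event, $g$ is updated by Lemma \ref{stress}(b). Fronts of the same family and sign may meet and separate freely, keeping their order. This is not an event.

Between two events (E4), no physical front is created, each (E2) destroys one, and each pair of fronts crosses at most once. So there are finitely many events.

Let $W^{ph}$ be the total strength that has entered the chains so far. The weight is
\[
a(x)=1+A\Big(\sum_{\text{1-fronts right of }x}|s|+\sum_{\text{2-fronts left of }x}|s|-W^{ph}\Big).
\]
An event leaves $\psi$ unchanged in $\Omega_t$ and does not increase $a$. Hence it does not increase $\E$. Step 3 will show inductively that the configuration stays small and that $a\ge\frac12$.

\step{Step 2: Construction of the shifts}
A \emph{fan interval} is a time interval $[t,t+r]$, free of events, with three properties: the fronts move with constant speeds, the groups at time $t$ are pure, and these groups are more than $2\Lambda r$ apart. On such an interval $G$, $L$ and $\RR$ are computed from the groups at time $t$, and $L,\RR$ are summed over both chains. Let $\N$ be the total strength of the non-physical fronts, and put
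\[
\ell=\kappa L-C_1(\RR+\tau+\N),
\]
with $C_1$ a large fixed constant.

\begin{lemma}\label{shift}
Suppose no event is pending at time $t_0$, and let $\theta'>0$. The fronts can be moved along piecewise linear paths until a time $t_1$ at which an event occurs or $t_1=T$, in such a way that the following holds. Finitely many non-overlapping fan intervals cover $[t_0,t_1]$ up to measure $\theta'$, and
\[
\E(t_1)+\int_{\mathrm{fan}}\ell\diff t\le\E(t_0)+\theta',
\]
where the integral is over these intervals.
\end{lemma}

\begin{proof}
Write $\E(t,x)$ for the functional when the fronts are at the positions $x=(x_j)$. Constants $C_*$ may depend on the present list of fronts. By \eqref{entropic},
\begin{equation}\label{onesided}
\E(t',x')\le\E(t,x)+C_*(t'-t+|x'-x|)\qquad\text{for }t\le t'.
\end{equation}
In particular $\E$ is continuous at $(t,x)$ for all $x$ and all but countably many $t$. Call a distance \emph{critical} if its vanishing triggers an event.

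\emph{Descent along any path.} Let $x(t)$ be an ordered Lipschitz path, with admissible speeds, on which no critical distance vanishes. For $t>t_0$ its groups are pure. We claim that for a.e.\ $t$ there are speeds $c$, nondecreasing in each group and interior to $I_i$ for the $i$-fronts, such that
\begin{equation}\label{descent}
\liminf_{r\to0+}\frac{\E(t+r,x(t)+rc)-\E(t,x(t))}{r}\le-\ell .
\end{equation}

For a.e.\ $t$, the fronts of a group have a common speed $\sigma$, and we use for all of them the traces along the first one. Apply the entropy inequality for $\eta(\cdot|\psi_j)$ between consecutive fronts. The integral over a gap is nonnegative, so its derivative is zero for a.e.\ $t$ at which the gap is closed. The terms on $\partial\Omega_t$ are nonpositive. Hence, for a.e.\ $t$, the derivative of $\E(t,x(t))$ is at most the sum over the groups of the first line of $\F$. For a non-physical group this line is at most a constant times its strength, by the entropy inequality across the jump of $u$.

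Now, at time $t+r$, move front $j$ from $x_j(t+r)$ to $x_j(t)+rc_j$. The displacement is $r(c_j-\sigma)+o(r)$. Definition \ref{trace} and the continuity of translations in $L^1$ give
\[
\frac1r\int_0^{\Lambda r}\dist\big(u(t+r,x_j(t+r)\pm y),K_\pm(t)\big)\diff y\to0\quad\text{in }L^1(\mathrm dt).
\]
So this holds for a.e.\ $t$ along a sequence $r\to0$. Along that sequence, the displacement changes $\E$ by at most $r$ times the second line of $\F$, plus $o(r)$. Proposition \ref{prop1} now gives \eqref{descent}.

\emph{A greedy path.} Fix $0<h<\theta<1$. A \emph{good step} is a straight move of duration at most $\theta r$, followed by a fan interval of length $r\in[h,\theta]$, such that the total change of $\E$ is at most $r(\theta-\ell)$. From the current point, take a good step if there is one. Otherwise take a \emph{bad step}, in which the $i$-fronts move with speed $\bar\lambda_i$ for a time $h$. Stop after the first step that leaves some critical distance at most $8\Lambda\theta$, or that ends within $4\theta$ of $T$ or of the next event (E4). If this is already so at $t_0$, take no step.

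We claim that the total duration of the bad steps tends to $0$ along a sequence $h\to0$. Choose the sequence so that the stopping times converge, and the paths converge uniformly to a path $x(t)$. On this path the critical distances are at least $4\Lambda\theta$. Let $t$ be a time before the limiting stopping time at which \eqref{descent} holds and $\E$ is continuous. Choose a small $r$ with
\[
\E(t+r,x(t)+rc)\le\E(t,x(t))+r(\theta/2-\ell),
\]
and then $0<r_0\ll\theta r$. Translate the $i$-fronts of $x(t)$ by $r_0\bar\lambda_i$, and the non-physical ones by $r_0\Lambda/2$. The resulting configuration has the same groups as $x(t)$. From any point close enough to $(t,x(t))$, a straight admissible move reaches it at time $t+r_0$. Continue with the speeds $c$ for a time $r$. By \eqref{onesided} and continuity, this is a good step once $h\le r$. So $t$ belongs to no bad step when $h$ is small. Dominated convergence proves the claim.

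Fix $h$ so that the bad steps last at most $\theta$ in total. After stopping, an event or the time $T$ can be reached within a time $C_*\theta$. If the small critical distance separates two $i$-fronts, move the $i$-fronts on its left with speed $\max I_i$ and the others with speed $\min I_i$. In the other cases use the speeds $\bar\lambda_i$. By \eqref{onesided}, the lemma holds with $C_*(1+T)\theta$ in place of $\theta'$, and $\theta$ is arbitrary.
\end{proof}

We apply the lemma with $\theta'=2^{-k}\tau$ the $k$-th time it is used. At the start of each fan interval we \emph{raise} the stress, replacing $g$ by $\max(g,G)$. This completes the construction. All but measure $\tau$ of $[0,T]$ is covered by fan intervals, and
\begin{equation}\label{energy1}
\E(T)+\int_{\mathrm{fan}}\ell\diff t\le\E(0)+\tau .
\end{equation}

\step{Step 3: Control of the total strength}
Let $W$ be the total strength of all fronts created so far, each counted at its creation. Every slope is $0$ or an earlier value of some $Z_j[g]$, so $|\zeta_j|\lesssim W$. For each event let $\delta$ be the quantity of Lemma \ref{stress}(b), summed over both chains. We claim that
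\begin{equation}\label{events}
\sum_{\text{events}}\delta\lesssim W,\qquad\sum_{\text{events}}\ \sum_{j\text{ retained}}|s_j|\,|\hat\psi_j^--\psi_j^-|\lesssim W^2 .
\end{equation}
A crossing of fronts $i,j$ contributes $O(|s_is_j|)$ to both sums. Each front changes type at most once, so each pair crosses at most three times. A cancellation of strength $s$ contributes $O(s)$ and $O(Ws)$, and the total cancelled strength is at most $W$. Events (E3) and (E4) change no left state. For them $\delta$ is bounded by a constant times the strength that leaves or enters the chains. This proves \eqref{events}.

The integral $\int g\diff\mu$ is $O(W^2)$, and it changes by $O(W\delta)$ at an event. So its total increase at all raisings is also $O(W^2)$. Consider the mismatch
\[
\M=\sum_j|s_j|\,|\zeta_j-Z_j[g]|,
\]
summed over both chains. It starts at zero and drops to zero at each reset of the slopes. Its total increase is $O(W^2)$: at raisings we use Lemma \ref{stress}(a), at events Lemma \ref{stress}(b) and \eqref{events}, and a front entering a chain adds $O(W|s|)$.

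The strength created at an event (E4) is the value of $\M$ just before it. The events (E2) create $O(W^2)$ in total. Hence after each event the new value of $W$ is at most $W_0+CW^2$, where $W$ is the value before the event. For small $\eps$, induction gives $W\le2W_0\lesssim\eps$.

It follows that the states and slopes are $O(\eps)$, and that new fronts have strength at most $\tau$. So the configuration stays small, and $a\ge\frac12$. Finally, $\M$ and $\N$ are reset to zero at each event (E4), so
\begin{equation}\label{stale}
\int_0^T(\M+\N)\diff t\lesssim\tau .
\end{equation}

\step{Step 4: Absorption of the slope error}
Consider the potential energy
\[
\mathcal Q=\sum_jg_j(x_{j+1}-x_j)\ge0,
\]
summed over both chains. It vanishes initially. It does not increase at events, because $\hat g\le g$. It does not change at raisings, because $G$ vanishes on gaps of positive length. Outside the fan intervals, $|\dot{\mathcal Q}|\lesssim1$.

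Let $\langle y,y'\rangle=\sum m_jy_jy_j'$, with norm $|\cdot|_m$, and put $\Delta=\nu[g]-\nu[G]$. Summation by parts gives, for any vector $y$,
\[
\sum_j(g_j-G_j)(y_{j+1}-y_j)=\langle\Delta,y\rangle .
\]
On a fan interval $g\ge G\ge0$ and $g$ is compressive, so $\langle\Delta,\nu[g]\rangle\le0$. Therefore
\[
\langle\Delta,c\rangle\le\langle\Delta,c-\nu[G]\rangle-|\Delta|_m^2\le\tfrac12|c-\nu[G]|_m^2-\tfrac12|\Delta|_m^2 .
\]
Since $\dot{\mathcal Q}=\langle\Delta,c\rangle+\sum G_j(c_{j+1}-c_j)$, this says that $2\dot{\mathcal Q}+|\Delta|_m^2\le L$. Integrating,
\[
\int_{\mathrm{fan}}|\Delta|_m^2\diff t\le\int_{\mathrm{fan}}L\diff t+C\tau .
\]
By Cauchy--Schwarz, $\|g-G\|_{L^\infty}^2\lesssim W|\Delta|_m^2$. So Lemma \ref{stress}(a) gives $\RR\lesssim\M+W^2|\Delta|_m^2$. With \eqref{stale} we get
\[
\int_{\mathrm{fan}}\RR\diff t\lesssim\eps^2\int_{\mathrm{fan}}L\diff t+\tau .
\]
For small $\eps$ this term can be absorbed in \eqref{energy1}. Writing $\delta_0=\|u_0-\bar u_0\|_{L^2(\Omega_0)}$, we obtain, as $\tau\to0$,
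\begin{equation}\label{energy2}
\|u(T)-\psi(T)\|_{L^2(\Omega_T)}^2+\int_{\mathrm{fan}}(L+\RR)\diff t\lesssim\delta_0^2+o(1).
\end{equation}

\step{Step 5: Comparison with the semigroup}
On a fan interval $[t,t+r]$, the function $S_r\psi(t)$ consists of Riemann solutions that do not interact. Proposition \ref{prop2} and Cauchy--Schwarz give
\[
\|\psi(t+r)-S_r\psi(t)\|_{L^1(\Omega_{t+r})}\lesssim r\big(L^{1/2}+\RR^{1/2}+\tau+\N\big).
\]
On any other interval of length $r$, the left side is $O(r)$. Add up the increments of $t\mapsto S_{T-t}\psi(t)$ in $L^1(\Omega_T)$, using (S1). By \eqref{stale} and \eqref{energy2},
\[
\|\psi(T)-S_T\bar u_0\|_{L^1(\Omega_T)}\lesssim\sqrt T\,\delta_0+o(1).
\]
Together with \eqref{energy2}, this gives \eqref{est} as $\tau\to0$. \qed

\section{Proof of Propositions \ref{prop1} \& \ref{prop2}}\label{proppf}
In this section the implicit constants are independent of $A$, $\rho$ and the parameter $k$ introduced below, unless stated otherwise. We write $\|\cdot\|$ for the $L^2$ norm. Reflecting $u^1$ if necessary, we assume that the group has positive sign.

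Join its states by the curve $\psi(\mu)$, $0\le\mu\le m$, which is piecewise straight in the coordinates $z$ and has $\psi^1(\mu)=\psi_0^1+\mu$. Then $\psi'=(1,O(\rho))$. With $\nu=\nu[G]$, define $e$ by
\begin{equation}\label{curve}
\big(f(\psi)-Gr_1(\psi)\big)'=\nu\psi'+e .
\end{equation}
On cell $j$ we have $e^1=(f^1(\psi))'-b_j=O(\tau)$, and
\[
\nabla z^2\cdot e=(\lambda_2-\nu-G\chi_2)\,(z^1)'\,\big(\zeta_j-Z(\psi,G,\nu)\big).
\]
Also $Z(\psi,G,\nu)=Z_j[G]+O(\tau)$ there. Hence
\begin{equation}\label{ebound}
\|e\|^2\lesssim\RR+\tau^2m .
\end{equation}

We first reduce a jump to a scalar function. Let $u_-\in B_\rho$ and $\sigma=\bar\lambda_1+O(\rho)$. Put
\[
\Phi(v)=f(v)-f(u_-)-\sigma(v-u_-),\qquad P(v)=q(u_-;v)-\sigma\eta(u_-|v).
\]
Then $\mathrm dP=\Phi\cdot\mathrm d(\eta'(v))$. If $\Phi(u_+)=0$, then $q(u_+;v)-\sigma\eta(u_+|v)=P(v)-P(u_+)$.

In the variable $\eta'(v)$, the Hessian of $P$ is $(f'-\sigma)(\eta'')^{-1}$. Its off-diagonal entries are $O(|v|)$, and its second diagonal entry is close to $\bar\lambda_2-\bar\lambda_1>0$. So $\xi=\partial_1\eta(v)$ and $Y=\Phi^2(v)$ are coordinates on a fixed neighborhood of $0$. On each level set of $\xi$, the function $P$ has a nondegenerate minimum at $Y=0$. We can therefore write
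\[
P=P_0(\xi)+P_\perp(\xi,Y),\qquad\Phi^1=\mathcal G(\xi,Y),\qquad\Gamma:=\mathcal G(\cdot,0)=P_0' .
\]
Here $P_\perp/Y^2$ is smooth and bounded below by a positive constant, and $\partial_Y\mathcal G=O(\rho)$ for states of size $O(\rho)$. Write $\xi_\pm=\xi(u_\pm)$. If $\Phi(u_+)=0$, then $\Gamma(\xi_\pm)=0$.

\begin{lemma}\label{liu}
A small 1-shock $(u_-,u_+)$ of speed $\sigma$ satisfies the Liu condition if and only if $(\xi_+-\xi_-)\Gamma\ge0$ between $\xi_-$ and $\xi_+$. If $\xi_-<\xi_+$, this holds whenever the two states are joined by a curve in $B_{C\rho}$ on which $\Phi$ is a nonnegative multiple of $r_1$.
\end{lemma}

\begin{proof}
We have $\Phi^1(v)=\Gamma(\xi(v))+O(\rho)|\Phi^2(v)|$. So $\Phi^1(v)$ and $\Gamma(\xi(v))$ have the same sign when $|\Phi^2(v)|\le|\Phi^1(v)|$. If $v$ is on the Hugoniot curve of $u_-$, with speed $\sigma(v)$, then $\Phi(v)=(\sigma(v)-\sigma)(v-u_-)$, and $v-u_-$ is nearly parallel to the first axis. Both assertions follow.
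\end{proof}

The same criterion holds for the second family. It shows that the Liu condition is invariant under $x\mapsto-x$.

The next lemma replaces the coercivity that genuine nonlinearity would provide.

\begin{lemma}\label{scalar}
Let $|\Gamma''|\le1$ on $\R$, and let $\alpha\le\beta$. Suppose that $\Gamma(\alpha)=\Gamma(\beta)=0$, that $\Gamma$ does not change sign on $[\alpha,\beta]$, and that $\Gamma'(\alpha)=0$ if $\alpha=\beta$. Let $J$ be a compact interval and $d=\dist(\cdot,[\alpha,\beta])$. Put $\Sigma=[\alpha,\beta]\setminus J$ if $\Gamma\ge0$ on $[\alpha,\beta]$, and $\Sigma=[\alpha,\beta]$ otherwise. Define
\[
\D=\int_\Sigma|\Gamma|+\int_{J\setminus[\alpha,\beta]}(|\Gamma|+d^2).
\]
Then $\int_J\omega\Gamma'\le C\|\omega\|_{L^2(J)}\D^{1/2}$ for every bounded nondecreasing $\omega$ on $J$.
\end{lemma}

\begin{proof}
Let $h$ be the convex envelope of $\Gamma$ on $J$. Then $0\le h''\le1$, and $\int_J\omega(\Gamma-h)'\le0$, with equality for $\omega=h'$. It suffices to show $\|h'\|^2\lesssim\D$. Let $D=\int_\alpha^\beta|\Gamma|$.

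\underline{Case 1: $D\le2\D$.} Since $\|h'\|\le\|\Gamma'\|_{L^2(J)}$, we estimate the latter. First, $\int_\alpha^\beta(\Gamma')^2=-\int_\alpha^\beta\Gamma\Gamma''\le D$. Let $M=\max_{[\alpha,\beta]}|\Gamma'|$. As $\Gamma'$ has a zero in $[\alpha,\beta]$, we have $|\Gamma'|\ge M/2$ on a subinterval of length $M/2$. So $M^3\lesssim D$. On $J\setminus[\alpha,\beta]$ we have $|\Gamma'|\le M+d$, and the measure $l$ of this set satisfies $l^3\lesssim\int_Jd^2$. Therefore
\[
\|\Gamma'\|^2_{L^2(J)}\lesssim D+M^2l+\int_Jd^2\lesssim\D .
\]

\underline{Case 2: $D>2\D$.} Now $\Gamma\ge0$ on $[\alpha,\beta]$, and $J'=J\cap[\alpha,\beta]$ carries more than half of $D$. We first show that $|\Gamma'|\le2|J|$ on $J$. Suppose, say, that $\Gamma'>2|J|$ at a point of $J$. Then $\Gamma$ is strictly increasing on $J\cup(J+|J|)$. So $J'+|J|$ lies in $[\alpha,\beta]$, overlaps $J$ in at most a point, and carries more of $D$ than $J'$. This is impossible. In particular $|h'|\le2|J|$.

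Integration by parts gives
\[
\|h'\|^2=\big[h'\Gamma\big]_{\partial J}-\int_J\Gamma h''\le\big[h'\Gamma\big]_{\partial J}+\D .
\]
Let $b$ be the right endpoint of $J$, and put $M=|h'(b)|$ and $\gamma=|\Gamma(b)|$. Let $[b-l,b]$ be the maximal interval, possibly a point, on which $h$ is affine. Since $M\le2|J|$ and $h''\le1$, we have $M^3+M^2l\lesssim\|h'\|^2$. Also $|\Gamma'(b)|\le M+l$. Thus, if $\gamma>0$, we have $|\Gamma|\ge\gamma/2$ within a distance $\gamma/(4(M+l+\sqrt\gamma))$ of $b$.

We know that $\Gamma(\beta)=0$, and the interval between $b$ and $\beta$ is counted in $\D$. Hence $\gamma^2\lesssim\D\,(M+l+\sqrt\gamma)$, and so
\[
M\gamma\lesssim M(M+l)^{1/2}\D^{1/2}+M\D^{2/3}\lesssim\|h'\|\D^{1/2}+\|h'\|^{2/3}\D^{2/3}.
\]
The left endpoint is treated in the same way. Young's inequality finishes the proof.
\end{proof}

\step{Proof of Proposition \ref{prop1}}
If $K_-\cup K_+$ is a single point, $\F$ does not depend on $\sigma$, and we take $\sigma$ to be the value of $\lambda_1$ there. In all cases, then, $\sigma=\bar\lambda_1+O(\rho)$. Let $u_-$ minimize $\xi$ on $K_-$, and let $u_+$ maximize $\xi$ on $K_+$. Let $[\alpha,\beta]$ be the interval with endpoints $\xi_\pm$. If $\alpha=\beta$, then $u_-=u_+$ and $\sigma=\lambda_1(u_-)$, so $\Gamma'(\alpha)=0$.

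Along $\psi$ we have $\xi'=1+O(\rho)$. Let $J$ be the range of $\xi$ on the curve. We regard functions of $\mu$ as functions on $J$, and conversely. By Lemma \ref{liu}, Lemma \ref{scalar} applies, after extending $\Gamma$ to $\R$ and dividing by a constant. We use its notation $d,\D,D$. Note that $P(u_+)-P(u_-)=D$.

Put $\hat d=\xi_--\xi$ for $\xi<\alpha$, and $\hat d=\xi-\xi_+$ for $\xi>\beta$. Outside $[\alpha,\beta]$ we have $\hat d\ge d$, and
\begin{equation}\label{taylor}
\Gamma\le Cd\hat d,\qquad d\,|\Gamma'|\le|\Gamma|+Cd^2 .
\end{equation}
The second bound is Taylor's formula. For the first, if $\xi_-\le\xi_+$ we use $\Gamma'(\alpha)\ge0\ge\Gamma'(\beta)$. Otherwise we use $|\Gamma|\lesssim|\xi-\alpha||\xi-\beta|=d\hat d$.

For a large constant $k$, define the nondecreasing function
\[
c=\sigma-k(\alpha-\xi)_++k(\xi-\beta)_+ ,
\]
and let $c_j$ be its mean on cell $j$. Interpolate the weight linearly, so that $A/2\le-a'\le2A$. Set
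\[
\omega=\nu-\sigma,\qquad\Theta=\Phi(\psi)-Gr_1(\psi),\qquad y=\Theta^2,\qquad X=\D+\|y\|^2+\|e\|^2 .
\]
By \eqref{curve}, $\Theta'=\omega\psi'+e$.

\emph{The cost.} Let $\tilde G=\mathcal G(\xi,y)-\Theta^1$. The identity $\Theta^1+G=\mathcal G(\xi,y+Gr_1^2)$ shows that $\tilde G=(1+O(\rho))G$. Differentiating the definition of $\tilde G$ gives
\begin{equation}\label{Gtilde}
\tilde G'=(\Gamma(\xi))'-\omega+O(|y|+\rho|\omega|+|e|).
\end{equation}
The function $\omega$ is nondecreasing, and is constant on each component of $\{\tilde G>0\}$. So $\int\omega\tilde G'=0$. Multiply \eqref{Gtilde} by $\omega$, integrate and apply Lemma \ref{scalar}. For small $\rho$ this yields
\begin{equation}\label{omega}
\|\omega\|^2\lesssim X,\qquad\text{and hence}\qquad\|y'\|^2\lesssim X .
\end{equation}
Next, by \eqref{taylor}, \eqref{Gtilde} and \eqref{omega},
\begin{equation}\label{Gdc}
\int G\,c'\le2\int\tilde G\,c'=-2\int(c-\sigma)\tilde G'\lesssim k\int d\,|\tilde G'|\lesssim kX .
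\end{equation}
Since $\sum G_j(c_{j+1}-c_j)=\int Gc'$ and $|c-\nu|\le kd+|\omega|$, we conclude that
\begin{equation}\label{Lbound}
L\lesssim k^2X .
\end{equation}

As $G$ vanishes at both ends of the curve, the first line of $\F$ equals $\F_1+\F_2$, where
\begin{align*}
\F_1&=a_n\big(P_0(\max J)-P_0(\xi_+)\big)-a_0\big(P_0(\min J)-P_0(\xi_-)\big),\\
\F_2&=\big[aP_\perp(\xi,y)\big]_0^m .
\end{align*}
Denote the second line of $\F$ by $\F_3$. Below, $c_0>0$ is a fixed small constant.

\emph{The principal term.} We claim that, if $A\rho$ is small,
\begin{equation}\label{F1}
\F_1\le-c_0\D+C\int d\hat d .
\end{equation}
Suppose first that $\xi_-\le\xi_+$ and that $J$ meets $[\alpha,\beta]$. Then
\[
\F_1=-a_n\int_{\max J}^\beta\Gamma-a_0\int_\alpha^{\min J}\Gamma .
\]
Outside $[\alpha,\beta]$ we have $\Gamma\le-|\Gamma|-d^2+Cd\hat d$ by \eqref{taylor}, and \eqref{F1} follows. In all other cases $\int_\Sigma|\Gamma|=D$, and $\Gamma\le0$ on $J\cap[\alpha,\beta]$. We then write
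\[
\F_1=-a_nD+\int_Ja\Gamma\diff\xi+\int a'\big(P_0(\xi)-P_0(\xi_-)\big)\diff\mu .
\]
Since $|P_0(\xi)-P_0(\xi_-)|\le D+d(|\Gamma|+Cd^2)$, the last integral is $O(A\rho)\D$. Again \eqref{F1} follows.

\emph{The transversal term.} Differentiating $aP_\perp$ and using \eqref{omega},
\begin{equation}\label{F2}
\F_2\le-(c_0A-C)\|y\|^2+C\|y\|X^{1/2}.
\end{equation}

\emph{The shift term.} For $u\in K_\pm$,
\[
\big(a\eta(u|\psi)\big)'=a'\eta(u|\psi)+a\,(\eta'(\psi))'\cdot(\psi-u)=a\,(\xi-\xi(u))+O(A\rho)|u-\psi| .
\]
Since $\Phi^2(u)=0$, we also have $|u-\psi|\lesssim|\xi-\xi(u)|+|y|+G$.

Where $c<\sigma$, the supremum in $\F_3$ is over $u\in K_-$, and $\xi(u)-\xi\ge\hat d$. Where $c>\sigma$, it is over $u\in K_+$, and $\xi-\xi(u)\ge\hat d$. Replacing $c_j$ by $c$ on each cell costs $O(kA\tau m)$. Finally, $\int dG\lesssim X$ by \eqref{Gdc}, because $c'\ge k/2$ on $\{d>0\}$. Thus
\begin{equation}\label{F3}
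\F_3\le-\frac k4\int d\hat d+CkA\rho X+CkA\tau m .
\end{equation}

Add \eqref{F1}, \eqref{F2} and \eqref{F3}. Choose $k$ and $A$ large, and then $\rho$ small. We obtain, with constants now depending on $k$ and $A$,
\[
\F\le-\frac{c_0}2X+C\|e\|^2+C\tau m .
\]
The proposition follows from \eqref{Lbound} and \eqref{ebound}. \qed

\step{Proof of Proposition \ref{prop2}}
We adapt the fixed point construction of wave curves in \cite{BB}. Let $(1,H(v,\gamma,\nu))$ be the direction at $v$ whose slope in the coordinates $z$ is $Z(v,\gamma,\nu)$. Then $|H|\le1$ and $|\partial_\nu H|\lesssim|\gamma|$.

Consider functions $y$ on $[0,m]$ with $y(0)=\psi_0^2$ and $|y'|\le1$, with the distance $\|y'-\hat y'\|$. Put $\varphi_y=(\psi_0^1+\mu,y)$. Let $\nu_y$ be the derivative of the convex envelope of $f^1(\varphi_y)$, and let $G_y$ be the height of $f^1(\varphi_y)$ above this envelope. Define
\[
\mathcal Ty=\psi_0^2+\int_0^\mu H(\varphi_y,G_y,\nu_y).
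\]
The function $\nu_y$ is the $L^2$ projection of $(f^1(\varphi_y))'$ onto the cone of nondecreasing functions. Therefore
\[
\|\nu_y-\nu_{\hat y}\|\lesssim\|y'-\hat y'\|,\qquad\|G_y-G_{\hat y}\|+\|y-\hat y\|\lesssim m\|y'-\hat y'\| .
\]
Also $G_y\lesssim m$. So $\mathcal T$ has Lipschitz constant $O(m)$ and is a contraction.

For $y=\psi^2$, the same projection property and \eqref{curve} give $\|\nu_y-\nu\|+\|G_y-G\|\lesssim\|e\|$ and $\|(\mathcal Ty-y)'\|\lesssim\|e\|$. Hence the curve $\varphi$ of the fixed point, with speed $\nu_*$ and height $G_*$, satisfies
\[
\|\varphi'-\psi'\|+\|\nu_*-\nu\|\lesssim\|e\|,\qquad\big(f(\varphi)-G_*r_1(\varphi)\big)'=\nu_*\varphi' .
\]
Let $U(x)=\psi_0+\int_{\{\nu_*<x\}}\varphi'\diff\mu$. Since $G_*$ vanishes at the ends of the interval $\{\nu_*<x\}$, we have
\[
f(U(x))=f(\psi_0)+\int_{\{\nu_*<x\}}\nu_*\varphi'\diff\mu .
\]
So $U(x/t)$ is a weak solution. Its jumps correspond to the intervals on which $\nu_*$ is constant. There $\Phi(\varphi)=G_*r_1(\varphi)$, so the jumps are Liu-admissible by Lemma \ref{liu}. By (S2), $U(x/t)$ is a trajectory of $S$.

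The function $\psi^{fan}$ is given by the same formula as $U$, with $(\psi,\nu)$ in place of $(\varphi,\nu_*)$. Hence $\|U-\psi^{fan}\|_{L^1(-\Lambda,\Lambda)}$ and $|\varphi(m)-\psi_n|$ are both $O(m^{1/2}\|e\|)$. We conclude by (S1) and \eqref{ebound}. \qed

\section{Proof of Theorems \ref{thmT} \& \ref{thmL}}\label{entsol}
Assume (R). Entropy pairs satisfy $\partial_{z^i}q=\lambda_i\partial_{z^i}\eta$. We recall a standard representation (\cite{PT}; see also \cite[Section 2]{Ta}). Given $\bar z$ in the rectangle, there is a smooth kernel $\Xi(z;\omega)$, with $\Xi=1$ on $\{z^2=\bar z^2\}$ and $\Xi(z;z^1)>0$, such that
\begin{equation}\label{rep}
\eta_\phi(z)=\int_{\bar z^1}^{z^1}\Xi(z;\omega)\phi(\omega)\diff\omega
\end{equation}
is a $C^2$ entropy for every $\phi\in C^1$. We normalize its flux to vanish on $\{z^1=\bar z^1\}$.

Take $\phi=(\omega-\bar z^1)_+^2e^{k\omega}$ with $k$ large. Then the pair vanishes for $z^1\le\bar z^1$, and $\partial_{z^1}\eta_\phi>0$ for $z^1>\bar z^1$. On the latter set $\eta_\phi>0$, and if $\sigma\notin\lambda_1(\V)$ then $q_\phi-\sigma\eta_\phi$ has the strict sign of $\lambda_1-\sigma$. There are analogous pairs on the other side of $\bar z^1$, and for the coordinate $z^2$. We call all of these \emph{one-sided pairs}.

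\subsection{Traces}
The key fact is that planar fields with disjoint supports have disjoint normal traces.

\begin{lemma}\label{disjoint}
Let $B,\hat B$ be bounded, compactly supported vector fields in the $(t,y)$-plane. Suppose they vanish for $y<0$, their divergences are finite measures, and $|B||\hat B|=0$ a.e. Let $b(t)\diff t$ and $\hat b(t)\diff t$ be the parts of their divergences on $\{y=0\}$. Then $b\hat b=0$ a.e.
\end{lemma}

\begin{proof}
We use Smirnov's theorem \cite[Theorem C]{Sm}. It states that a finite vector measure $B$ whose divergence is a finite measure is the sum of a divergence-free measure and a superposition of oriented simple curves. There is no cancellation in $|B|$, and no cancellation among the endpoints of the curves, which make up $\dv B$.

Let $B_\delta$ be the superposition of the curves that have no endpoint in the strip $\{0<y<\delta\}$. Then $|B_\delta|\le|B|$, and $B_\delta$ is divergence-free in the strip. Its trace $b_\delta$ satisfies
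\[
\|b_\delta-b\|_{L^1}\le|\dv B|(\{0<y<\delta\})\to0 .
\]
Do the same for $\hat B$. We may thus assume that both fields are divergence-free in a strip. They then have Lipschitz stream functions $\phi,\hat\phi$ on a closed rectangle $Q=[t_1,t_2]\times[0,\delta]$. These satisfy $|\nabla\phi||\nabla\hat\phi|=0$ a.e., and $\phi_t=b$, $\hat\phi_t=\hat b$ on $y=0$.

Suppose both boundary derivatives exist and are nonzero on a set $E\subset(t_1,t_2)$ of positive measure. By the coarea formula, almost every level set of $\phi$ has three properties: it has finite length, it meets $\partial Q$ in a finite set, and $\hat\phi$ is differentiable with $\nabla\hat\phi=0$ at $\mathcal H^1$-a.e.\ point of it. Since $\phi_t\ne0$ on $E$, the level set through $(t,0)$ has these properties for a.e.\ $t\in E$.

For small $r$, this level set separates $(t-r,0)$ from $(t+r,0)$ in $Q$, and meets the segment between them only at $(t,0)$. As $Q$ is unicoherent, one of its components $\mathcal C$ separates the two points. Then $\mathcal C$ contains $(t,0)$ and is not a point, so $\mathcal H^1(\mathcal C)>0$. The set $\hat\phi(\mathcal C)$ is connected and null, so $\hat\phi$ is constant on $\mathcal C$.

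Thus the level set of $\hat\phi$ through $(t,0)$ meets $\{\nabla\hat\phi=0\}$ in a set of positive length. Since $\hat\phi_t\ne0$ on $E$, this happens for a set of levels that is not null. This contradicts the coarea formula for $\hat\phi$.
\end{proof}

Call two entropy pairs \emph{disjoint} if at every state at least one of them vanishes.

\begin{lemma}\label{reduce}
Let $\pi$ be a probability measure on $\V$. Suppose that
\[
\langle\pi,q_1-\sigma\eta_1\rangle\,\langle\pi,q_2-\sigma\eta_2\rangle=0
\]
for all disjoint $C^2$ entropy pairs. Then $\pi$ is supported on a $\sigma$-arc. In particular, two states at which $q-\sigma\eta$ agrees for all $C^2$ entropy pairs lie on one $\sigma$-arc.
\end{lemma}

\begin{proof}
By (R) and symmetry we may assume $\sigma\notin\lambda_2(\V)$. The one-sided pairs for $z^2$ show that $\pi$ cannot charge both sides of a level of $z^2$. So it is supported on a line $\{z^2=\bar z^2\}$.

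Let $\bar z$ be interior to the smallest segment of this line that contains the support. If $\phi$ is supported in $\{\omega>\bar z^1\}$, then \eqref{rep} gives
\[
\langle\pi,q_\phi-\sigma\eta_\phi\rangle=\int\phi(\omega)\big(\lambda_1(\omega,\bar z^2)-\sigma\big)\,\pi(\{z^1>\omega\})\diff\omega .
\]
A similar formula holds on the other side. If $\lambda_1(\bar z)\ne\sigma$, bump functions on the two sides of $\bar z^1$ contradict the hypothesis. So $\lambda_1=\sigma$ on the segment.

For the last assertion, take $\pi$ to be the mean of the two Dirac masses.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmT}]
Every $C^2$ entropy $\tilde\eta$ has nonnegative Hessian after adding a multiple of $\eta$. So its production is a locally finite measure. In the coordinates $t$ and $y=x-\gamma(t)$, the field $(\tilde\eta(u),\tilde q(u)-\dot\gamma\tilde\eta(u))$ is therefore bounded and has measure divergence. Let $b_{\tilde\eta}(t)$ be its weak normal trace from $y>0$.

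Take any sequence $r\to0$. Along a subsequence, the measures $\frac1r\int_0^r\delta_{u(t,\gamma(t)+y)}\diff y$ converge to a Young measure $\pi_t$, and
\[
\langle\pi_t,\tilde q-\dot\gamma\tilde\eta\rangle=b_{\tilde\eta}(t)\quad\text{for a.e. }t.
\]
Apply Lemma \ref{disjoint}, after a cutoff, to a countable family of disjoint pairs that is dense in the uniform norm. By Lemma \ref{reduce}, $\pi_t$ is supported on a maximal $\dot\gamma(t)$-arc $K_+(t)$ for a.e.\ $t$.

By the same lemma, $K_+(t)$ is the set of states at which $\tilde q-\dot\gamma(t)\tilde\eta=b_{\tilde\eta}(t)$ for a countable dense family of pairs. So it is measurable in $t$ and independent of the sequence. Since $\langle\pi_t,\dist(\cdot,K_+(t))\rangle=0$ for every limit $\pi_t$, the convergence in Definition \ref{trace} follows. The left side is the same.
\end{proof}

\subsection{Large perturbations}
We now prove Theorem \ref{thmL}. By Theorem \ref{thmT}, $u$ has the trace property, and its traces are points $u_\pm$. We add to $\E$ some entropies that vanish near $0$, and show that the conclusion of Proposition \ref{prop1} then holds for all traces.

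\step{Step 1: Auxiliary entropies}
Fix $\lambda_*$ and $\lambda^*$ with $\max_\V\lambda_1<\lambda_*<\lambda^*<\min_\V\lambda_2$, and fix $A$ large. For each sign $\varsigma$ we construct an entropy pair $(\eta_{1,\varsigma},q_{1,\varsigma})$, vanishing near $0$, such that the functions
\[
E=\varsigma u^1+A\eta+\eta_{1,\varsigma},\qquad F=\varsigma(f^1-f^1(0))+Aq+q_{1,\varsigma}
\]
satisfy
\begin{equation}\label{alt}
E>0\quad\text{or}\quad F-\lambda_*E>0\qquad\text{at every }u\in\V\setminus\{0\}.
\end{equation}

Near $0$, at points where $E\le0$, Taylor's formula gives
\[
F-\lambda_*E\ge(\lambda_*-\bar\lambda_1)|E|+\tfrac A2(\bar\lambda_2-\bar\lambda_1)|u^2|^2-C|u|^2-CA|u|^3,
\]
and $|u^1|\le|E|+CA|u|^2$. If $A$ is large, the right side is positive for small $u\ne0$. So \eqref{alt} holds in a punctured neighborhood of $0$.

Next use \eqref{rep}, with $\bar z=0$ and $\phi$ vanishing near $0$, to arrange that $\varsigma\partial_{z^1}E>0$ on the whole segment $\{z^2=0\}$. On this segment $E>0$ where $\varsigma z^1>0$. Where $\varsigma z^1<0$,
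\[
F-\lambda_*E=\int_0^{z^1}(\lambda_1-\lambda_*)\,\partial_{z^1}E>0 .
\]
By compactness, \eqref{alt} holds on a strip $\{|z^2|\le2\rho'\}$ minus the origin.

Finally, add large multiples of the one-sided pairs supported in $\{z^2\ge\rho'\}$ and $\{z^2\le-\rho'\}$. This does not decrease $E$ or $F-\lambda_*E$, and it makes $E>0$ outside the strip. So \eqref{alt} holds. The entropies $\eta_{2,\varsigma}$ are obtained by reflection, using $\lambda^*$.

Fix $\rho\le\rho_0$ so small that Proposition \ref{prop1} applies and all four pairs vanish on $B_\rho$. By \eqref{alt} and compactness, there are $M,\delta,\delta_1>0$, with $\delta<\rho/2$, such that the following holds. For each $u\in\V\setminus B_{\rho/2}$ there is $c\in[1-M,\lambda_*]$ with
\begin{equation}\label{margin}
F-cE\ge\delta_1\quad\text{at all states within }\delta\text{ of }u .
\end{equation}
We take $I_1=[-M,(2\lambda_*+\lambda^*)/3]$, and define $I_2$ symmetrically. The value of $M$ does not affect the choice of $A$ and $\rho$ in Proposition \ref{prop1}.

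\step{Step 2: The modified functional}
Let $a_{1,\varsigma}(x)$ be the total strength of the 1-fronts of sign $\varsigma$ to the right of $x$. Let $a_{2,\varsigma}(x)$ be that of the 2-fronts of sign $\varsigma$ to the left of $x$. Replace the integrand of $\E$ by
\[
a\,\eta(u|\psi)+\sum_{i,\varsigma}a_{i,\varsigma}\,\eta_{i,\varsigma}(u),
\]
and subtract from $a$ a constant $A'$ times the total strength that has entered or left the chains so far.

Since $\psi=O(\eps)$, we have $|\eta_{i,\varsigma}(u)|+|q_{i,\varsigma}(u)|\lesssim\eta(u|\psi)$. So, for $A'$ large, the integrand does not increase at events. For $\eps$ small it is comparable to $\eta(u|\psi)$, its Hessian is at least $\eta''/4$, and its flux is at most $\Lambda$ times the integrand if $\Lambda$ is large. Define $\F$ as before, using this entropy and its flux. The proof in Section \ref{thmpf} applies unchanged once the inequality of Proposition \ref{prop1} is verified.

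\step{Step 3: The dissipation inequality}
Consider a pure group of 1-fronts of sign $\varsigma$ and total strength $s$. Note that $L\lesssim s$ for any choice of speeds in $I_1$.

\underline{Case 1: $u_\pm\in B_\rho$.} The new terms vanish, and Proposition \ref{prop1} applies.

\underline{Case 2: $|u_+-u_-|\ge\delta$.} Such jumps dissipate $\eta$ at a rate at least some $D_0>0$. Otherwise, by compactness, some nontrivial jump would satisfy all the entropy inequalities and conserve $\eta$. It would then conserve every $C^2$ entropy $\tilde\eta$, since $C\eta\pm\tilde\eta$ have nonnegative Hessians. By Lemma \ref{reduce} its states would lie on one $\sigma$-arc, contrary to our assumption.

Taking $c_j=\bar\lambda_1$, we get $\F\le-D_0/4+Cs$. As $s\lesssim\eps$, this gives $\F+\kappa L\le0$ for small $\eps$.

\underline{Case 3: all other jumps, and equal traces outside $B_\rho$.} Now $u_\pm\notin B_{\rho/2}$ and $|u_+-u_-|<\delta$. Give all the fronts the speed $c$ from \eqref{margin}. Across the group, the integrand jumps by $-s(E+O(\eps))$, and its flux jumps by $-s(F+O(\eps))$. Use the entropy inequality for the integrand on the right of the group if $c\le\sigma$, and for the one on the left if $c>\sigma$. This gives
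\[
\F\le-s\Big(\min_\pm(F-cE)(u_\pm)-C\eps\Big)\le-\delta_1s/2 .
\]
So $\F+\kappa L\le0$, after decreasing $\kappa$ independently of $\eps$. \qed

\section{Applications}\label{appl}
We apply Theorem \ref{thmL} to \eqref{elast} and prove Theorem \ref{thmE}. Put
\[
c(w)=\sqrt{-p'(w)},\qquad\vartheta(w)=\int_0^wc,\qquad z^1=v+\vartheta,\qquad z^2=v-\vartheta .
\]
Then $\lambda_{1,2}=\mp c$, and the energy is a strictly convex entropy. The sets $\V_k=\{|v|+|\vartheta|\le k\}$ satisfy (R) and exhaust $\R^2$. Every $\sigma$-arc is a point, because $c$ is not constant on any interval.

\subsection{Convex entropies and invariant regions}
The construction in this subsection is classical (see \cite{Daf87,PT}). Entropy pairs solve $\eta_{ww}=c^2\eta_{vv}$ and $q_v=-\eta_w$. The Hessian of $\eta$ is nonnegative exactly when both functions $\alpha_\pm=c^{1/2}(\eta_{vv}\pm\eta_{\vartheta v})$ are nonnegative. They satisfy
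\[
(\partial_\vartheta\mp\partial_v)\alpha_\pm=\frac{c_\vartheta}{2c}\,\alpha_\mp ,
\]
and $c_\vartheta$ has the sign of $\vartheta$. So if $\alpha_\pm\ge0$ on $\{w=0\}$, then $\alpha_\pm\ge0$ everywhere. Moreover $\alpha_\pm$ are then nondecreasing along their characteristics, in the direction away from $w=0$.

The set $\V_k$ is the domain of determinacy of a segment of $\{w=0\}$. Hence every entropy with nonnegative Hessian on $\V_k$ extends to a convex entropy on $\R^2$. A bounded entropy solution with values in $\V_k$ is therefore an entropy solution in $\V_k$.

Let $\eta_k$ be the entropy with $\eta_k=(v-k)_+^3$ and $\partial_w\eta_k=0$ on $\{w=0\}$. It is convex. It vanishes on $\{v+|\vartheta|\le k\}$, and we normalize $q_k$ to vanish there too. Integrating $\alpha_\pm$ in $v$ shows that $\partial_{z^i}\eta_k\ge0$, with strict inequality where $z^i>k$. So $\eta_k>0$ off its stated zero set. Also $|\partial_w\eta_k|\le c\,\partial_v\eta_k$, and hence $|q_k|\le c\,\eta_k$.

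Integrating \eqref{entropic} over cones shows that $\{v+|\vartheta|\le k\}$ is invariant. By the symmetry $(x,v)\mapsto(-x,-v)$, so is $\V_k$. Thus all bounded entropy solutions with $\|u_0\|_{L^\infty}\le M$ take values in a single $\V_k$, which we may choose to contain $u_*$ in its interior.

\subsection{The Liu condition}
It remains to show that a jump satisfying all convex entropy inequalities is Liu-admissible. We use the symmetry above, and also $(w,v)\mapsto(-w,-v)$, which replaces $p(w)$ by $-p(-w)$. So we may assume $\sigma<0$ and $w_-\ge0$. Let
\[
\Delta(w)=-\frac{p(w)-p(w_-)}{w-w_-}.
\]
Then $\sigma^2=\Delta(w_+)$, and the Liu condition says that $\Delta\le\Delta(w_+)$ between $w_-$ and $w_+$.

The derivative $\Delta'(w)$ has the sign of $-\int_{w_-}^w(s-w_-)p''(s)\diff s$. So $\Delta$ increases for $w>w_-$. As $w$ decreases from $w_-$, the function $\Delta$ first decreases and then possibly increases; if $w_-=0$ it only increases. Thus the Liu condition holds if $w_+>w_-$ or $w_-=0$. In the remaining case, $w_->0$ and $w_+<w_-$, it suffices to prove that $\sigma\le-c(w_-)$.

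In that case the Rankine--Hugoniot relations and Cauchy--Schwarz give
\[
v_--v_+=|\sigma|(w_--w_+)\ge\vartheta_--\vartheta_+ .
\]
Hence $v_++|\vartheta_+|<z^1_-$. Also $z^2_-<z^1_-$. So for $k$ slightly smaller than $z_-^1$, the pair $(\eta_k,q_k)$ vanishes at $u_+$ and at the point with coordinates $(k,z^2_-)$. The entropy inequality gives
\[
0\le(q_k-\sigma\eta_k)(u_-)=\int_k^{z^1_-}(\lambda_1-\sigma)\,\partial_{z^1}\eta_k\diff z^1,
\]
where the integral is taken along $z^2=z^2_-$. Letting $k\uparrow z_-^1$, we get $\sigma\le\lambda_1(u_-)=-c(w_-)$.

All the hypotheses of Theorem \ref{thmL} are now verified, so \eqref{est} holds. Finally, $S_t\bar u_0$ is itself a bounded entropy solution, being a vanishing viscosity limit. This proves Theorem \ref{thmE}. \qed

\end{document}
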